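\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\title{Essential dimension of weakly tame finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
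\newtheorem*{claim*}{Claim}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  We prove that if $p \geq 5$ and a finite group with no non-trivial
  normal $p$-subgroup has an element of order $p^n$, then its
  essential dimension in characteristic zero is at least $n$. Brosnan,
  Reichstein and Vistoli had obtained this assuming a conjecture of
  Ledet. We deduce it from a bound for characters of finite groups
  acting on rationally connected varieties, which also gives
  logarithmic lower bounds for the essential dimension of $\Z/\ell\Z$
  over $\Q$ and of $PSL_2(\F_q)$ over $\C$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $V$ a faithful representation of $G$
over a field $k$. The essential dimension $\ed_k(G)$, introduced in
\cite{BR}, is the least transcendence degree over $k$ of a $G$-stable
intermediate field of $k(V)/k$ on which $G$ acts faithfully. For
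$p$-groups over $\C$ it is computed by the theorem of Karpenko and
Merkurjev \cite{KM}, but lower bounds which go beyond those coming
from the Sylow subgroups are hard to find. One says that $G$ is
\emph{weakly tame} at a prime $p$ if it has no non-trivial normal
$p$-subgroup. Put
\[
  b(d) = \binom{2d+1}{d},
\]
so $b$ is increasing and $b(d) < 4^d$ for $d \geq 1$. Our main result
is:

\begin{thm} \label{thm:ed}%
  Let $k$ be a field of characteristic zero and let $G$ be a finite
  group which is weakly tame at $p$ and has an element of order $p^n$,
  $n \geq 1$.
  \begin{enumerate}
  \item If $G$ acts faithfully on a smooth projective rationally
    connected variety of dimension $d$ over $k$, then
    $p^{n-1} < b(d)$.
  \item We have $\ed_k(G) > (n-1)\log_4 p$. In particular, if
    $p \geq 5$ then $\ed_k(G) \geq n$.
  \end{enumerate}
\end{thm}

Ledet conjectured \cite{ledet} that $\Z/p^n\Z$ has essential dimension
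$n$ in characteristic $p$; this has been proved only for $n \leq 2$.
Brosnan, Reichstein and Vistoli showed \cite[Proposition 4.3]{BRV}
that the conjecture implies $\ed_k(G) \geq n$ for all $k$ and $G$ as
in the theorem. They described an unconditional proof as beyond the
available methods, even for the groups $\Z/\ell\Z \rtimes \Z/p^n\Z$
with $\ell$ prime \cite[Remark 4.6]{BRV}. The Sylow subgroups of these
groups are cyclic, so they only give the bound $1$. The classification
of groups of essential dimension at most two \cite{BR,duncan} handles
$n \leq 3$, and Reichstein \cite{reichstein} proved that the essential
dimension tends to infinity with $n$. His proof uses the Jordan
property for rationally connected varieties \cite{PS-cremona}, hence
Birkar's boundedness theorem \cite{birkar}, and gives no explicit
bound.

Theorem \ref{thm:ed} establishes the inequality of \cite{BRV} for all
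$n$ and all primes $p \geq 5$. For $p = 2$ and $p = 3$ we do not prove
it in general: we get the weaker bounds $\ed_k(G) > (n-1)/2$ and
$\ed_k(G) > 0.79(n-1)$ respectively.

The geometric input is the following statement. By a character we mean
the character of a non-zero, possibly reducible, representation over
an algebraic closure $\bar{k}$ of $k$.

\begin{thm} \label{thm:char}%
  Let $k$ be a field of characteristic zero and let $G$ be a finite
  group acting on a smooth projective rationally connected variety $X$
  of dimension $d$ over $k$. Let $N$ be a normal subgroup of $G$ which
  acts non-trivially on $X$. Then $N$ has a character of degree at
  most $b(d)$ which takes values in $k$, is invariant under
  conjugation by $G$, and does not contain the trivial character.
\end{thm}

This also shows that $\ed_{\Q}(\Z/\ell\Z) > \log_4(\ell - 1)$ for
every prime $\ell$, that an element of prime order in the Cremona
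group of rank $d$ over $\Q$ has order at most $4^d$, and that a finite
simple subgroup of the complex Cremona group of rank $d$ embeds in
$GL_{b(d)}(\C)$; see \S\ref{sec:appl}.

\smallskip

We prove Theorem \ref{thm:char} by the classical method of termination
of adjunction. Suppose that $X$ is a counterexample of least dimension
and that $L$ is a $G$-linearised line bundle. We show that if $N$ acts
non-trivially on the sections of $L$, then it does so on the sections
of $\omega_X \otimes L$ (Proposition \ref{prop:adj}); on a rationally
connected variety this cannot go on for ever. The sections come from
cutting down a log canonical centre to a point, as in the work of
Angehrn and Siu \cite{AS}. To get the constant $4$ we cut with the
basis type divisors of Fujita and Odaka \cite{FO}, all at once. By an
argument of Zhuang \cite{zhuang}, they have a smallest centre through
the generic point. Since it is canonical, this centre is a fibre of a
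$G$-equivariant fibration, and the group then supplies enough sections
on the fibre for the next cut. That subvarieties which are extremal at
a general point give rise to fibrations is familiar from the theory of
Seshadri constants \cite{HK}.

\subsection{}

From now on all fields have characteristic zero. Varieties are
geometrically integral, and rational connectedness is meant over
$\bar{k}$. We refer to \cite{kollar} for rational curves and to
\cite[Chapter 9]{laz} for singularities of pairs and multiplier
ideals. For a finite group $H$, we denote by $O_p(H)$ its largest
normal $p$-subgroup.

\section{Preliminary results}

\subsection{Weighted linear systems} \label{sec:systems}

In \S\ref{sec:systems} and \S\ref{sec:sep}, $X$ is a smooth projective
variety of dimension $d \geq 1$ over an algebraically closed field,
$L$ is a line bundle on $X$, and points are closed points. By a
valuation we mean $v = \ord_E$, where $E$ is a prime divisor on a
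smooth projective variety $Y$ with a birational morphism to $X$. Its
centre is the image of $E$ in $X$, and its log discrepancy is
$A(v) = 1 + \ord_E(K_{Y/X})$. An effective $\Q$-divisor $D$ is log
canonical (lc) at $x$ if $v(D) \leq A(v)$ for all $v$ whose centre
contains $x$. This is an open condition on $x$, and it fails if $D$
has multiplicity greater than $d$ at $x$.

A \emph{weighted system} is a finite, possibly empty, family
$\cU = (U_j,a_j)_j$ of non-zero subspaces $U_j \subset H^0(X,L)$ and
rational numbers $a_j \geq 0$. Its \emph{weight} is
$|\cU| = \sum_j a_j$. A \emph{member} of $\cU$ is a divisor
\[
  D = \sum_j \frac{a_j}{\dim U_j} \sum_i \dv(s_{ji}),
\]
where $(s_{ji})_i$ is a basis of $U_j$ for each $j$. Thus
$D \sim_{\Q} |\cU| L$. We say that $\cU$ is \emph{lc at $x$} if all
its members are lc at $x$. A \emph{centre} of $\cU$ is either $X$
itself, or the centre of a valuation $v$ such that $v(D) \geq A(v)$
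for some member $D$ of $\cU$.

The next lemma and its proof are adapted from \cite[\S 3]{zhuang}.

\begin{lem} \label{lem:min}%
  Let $\cU$ be a weighted system.
  \begin{enumerate}
  \item Given two valuations $v_1$ and $v_2$, there is a member $D$ of
    $\cU$ which maximises both $v_1(D)$ and $v_2(D)$.
  \item If $\cU$ is lc at $x$, then among the centres of $\cU$
    containing $x$ there is one which is contained in all the others.
  \end{enumerate}
\end{lem}

\begin{proof}
  A valuation $v$ filters each $U_j$ by order of vanishing, and $v(D)$
  is maximal when each step of each of these filtrations is spanned by
  part of the chosen basis. Any two filtrations of a finite
  dimensional vector space admit a common basis with this property
  \cite[Lemma 3.1]{AZ}, which gives (1).

  For (2), let $Z_1$ be a centre through $x$ of least dimension and
  let $Z_2$ be any centre through $x$. To show that $Z_1 \subset Z_2$
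  we may assume that $Z_2 \neq X$, so also $Z_1 \neq X$. By (1), $Z_1$
  and $Z_2$ are lc centres of a single member $D$, and $(X,D)$ is lc
  in a neighbourhood of $x$. For an lc pair on a smooth variety, every
  irreducible component of the intersection of two lc centres is an lc
  centre \cite[Proposition 1.5]{kawamata}. So a component of
  $Z_1 \cap Z_2$ through $x$ is a centre of $\cU$. By the choice of
  $Z_1$, it equals $Z_1$.
\end{proof}

We denote the centre in (2) by $Z(\cU,x)$.

\begin{lem} \label{lem:count}%
  If $|\cU| = 1$ and $\dim U_j > b(d)$ for all $j$, then $\cU$ is not
  lc at any point $x$ of $X$.
\end{lem}

\begin{proof}
  List the monomials in $d$ variables in order of increasing degree.
  The first $b(d)$ of them are those of degree at most $d+1$. After
  homogenising, these become the monomials of degree $d+1$ in $d+1$
  variables, in which each variable has average exponent one. So the
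  first $b(d)$ monomials have average degree $d$, and any longer
  initial segment of the list has average degree greater than $d$.

  Choose a basis of $U_j$ compatible with the filtration by
  multiplicity at $x$, and order it by increasing multiplicity. The
  number of its elements of multiplicity $m$ is at most the number of
  monomials of degree $m$, so the multiplicity of the $i$th element is
  at least the degree of the $i$th monomial. The member of $\cU$
  defined by these bases therefore has multiplicity greater than $d$
  at $x$.
\end{proof}

We write $\cU + tU$ for the system obtained by adding the pair $(U,t)$
to $\cU$.

\begin{lem} \label{lem:cut}%
  Let $\cU$ be a weighted system with $|\cU| < 1$ which is lc at $x$,
  and let $Z = Z(\cU,x)$. Let $U \subset H^0(X,L)$ be a subspace such
  that no non-zero element of $U$ vanishes identically on $Z$. Suppose
  that $U$ and all the $U_j$ have dimension greater than $b(d)$. Then
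  there is a rational number $t \geq 0$ such that $\cU' = \cU + tU$
  has weight less than one, is lc at $x$, and satisfies
  $Z(\cU',x) \subsetneq Z$.
\end{lem}

\begin{proof}
  For a member $D$ of $\cU$ and a member $D'$ of the system $(U,1)$,
  consider the threshold
  \[
    t(D,D') = \sup\{ c \geq 0 : D + cD' \text{ is lc at } x \}
    \in \Q_{\geq 0} \cup \{\infty\}.
  \]
  The pairs $(D,D')$ are parametrised by a variety, namely a product
  of general linear groups. By resolution, generic smoothness and
  noetherian induction, this variety has a finite stratification such
  that the family has a simultaneous log resolution over each
  stratum. Hence $t(D,D')$ takes only finitely many values; let $t$ be
  the least. Then $\cU' = \cU + tU$ is lc at $x$, and $t < 1 - |\cU|$
  by Lemma \ref{lem:count}.

  Choose $(D,D')$ with $t(D,D') = t$. On a log resolution we find a
  valuation $v$, whose centre $Z_1$ contains $x$, with $v(D') > 0$ and
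  $v(D + tD') = A(v)$. So $Z_1$ is a centre of $\cU'$. As $v(D') > 0$,
  some non-zero element of $U$ vanishes on $Z_1$, so
  $Z \not\subset Z_1$. On the other hand, $Z$ is also a centre of
  $\cU'$. Thus $Z(\cU',x) \subset Z \cap Z_1 \subsetneq Z$.
\end{proof}

\subsection{Separating two points} \label{sec:sep}

\begin{lem} \label{lem:nadel}%
  Let $W \subset H^0(X,L)$ be a subspace defining a generically finite
  rational map $\phi$. Let $x_1 \neq x_2$ be points outside the base
  locus of $W$ at which $\phi$ is quasi-finite. Let $\cU$ be a
  weighted system of subspaces of $W$, with $|\cU| < 1$, which is lc
  at $x_i$ and has $\{x_i\}$ as a centre for $i = 1,2$. Then
  $\omega_X \otimes L$ has a section which vanishes at $x_2$ but not
  at $x_1$.
\end{lem}

\begin{proof}
  Put $c = |\cU|$. By Lemma \ref{lem:min}(1), there are valuations
  $v_i$ with centre $x_i$ and a member $D$ of $\cU$ such that
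  $v_i(D) = A(v_i)$ for $i = 1,2$. Let $\mu: Y \to X$ be a resolution
  of the base ideal of $W$ which is an isomorphism outside the base
  locus, and view the $x_i$ as points of $Y$. Write $\mu^*L = M + B$,
  where $B$ is the fixed part of $W$. Then $M$ is nef and big, and
  $D_Y = \mu^*D - cB \sim_{\Q} cM$ is effective and agrees with $D$
  near $x_1$ and $x_2$.

  The products $s_1s_2$, with $s_i \in W$ vanishing at $x_i$, span a
  linear subsystem of $|2M|$ which has $x_1$ and $x_2$ as isolated
  base points. Let $H$ be a general member of it. Choose rational
  numbers $\epsilon, \delta \in (0,1)$ with $c + 2\epsilon < 1$ and
  $\delta A(v_i) \leq \epsilon$ for $i = 1,2$. Put
  \[
    \Delta = (1-\delta)D_Y + \epsilon H ,
  \]
  and let $\cJ$ be the multiplier ideal of $\Delta$. Since
  $v_i(\Delta) \geq A(v_i)$, the ideal $\cJ$ is non-trivial at $x_i$.
  Since $D_Y$ is lc near $x_i$, the multiplier ideal of
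  $(1-\delta)D_Y$ is trivial there, so by Bertini's theorem
  \cite[Example 9.2.29]{laz} $\cJ$ is trivial on a punctured
  neighbourhood of $x_i$. Thus $x_1$ and $x_2$ are isolated points of
  the zero scheme of $\cJ$.

  The class $M - \Delta$ is a positive multiple of $M$, so
  $H^1(Y, \omega_Y \otimes M \otimes \cJ) = 0$ by Nadel vanishing
  \cite[Theorem 9.4.8]{laz}. Hence $\omega_Y \otimes M$ has a section
  which vanishes at $x_2$ but not at $x_1$. This suffices, because
  $\mu_*(\omega_Y \otimes M) \subset \omega_X \otimes L$, with
  equality near $x_1$ and $x_2$.
\end{proof}

\subsection{Two facts about linear groups}

Both parts of the following lemma are well known; the second is proved
by Minkowski's method of reduction modulo $p$.

\begin{lem} \label{lem:linear}%
  Let $H$ be a finite group and let $\sigma \in H$.
  \begin{enumerate}
  \item Let $N$ be a normal subgroup with $H = N\langle\sigma\rangle$.
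    Any representation $\pi$ of $N$ over $\bar{k}$ whose character is
    $H$-invariant extends to $H$.
  \item If $H \subset GL_r(\bar{k})$, the order of $\sigma$ is a power
    of $p$, and $r \leq p^a$, then $\sigma^{p^a} \in O_p(H)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  For (1), let $e = [H:N]$. By invariance, there is a matrix $T$ with
  $T\pi(\rho)T^{-1} = \pi(\sigma\rho\sigma^{-1})$ for all
  $\rho \in N$. The invertible matrix $C = T^e\pi(\sigma^e)^{-1}$
  commutes with $\pi(N)$ and with $T$, and it has an $e$th root $R$
  which is a polynomial in $C$. Then $(TR^{-1})^e = \pi(\sigma^e)$, so
  we may extend $\pi$ by sending $\sigma$ to $TR^{-1}$.

  For (2), we may realise the representation over a number field, and
  hence over the ring of integers of a finite extension of $\Q_p$. The
  kernel in $H$ of reduction modulo the maximal ideal is a normal
  $p$-subgroup. The reduction $\bar{\sigma}$ of $\sigma$ is a
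  unipotent matrix of size $r$, so
  $\bar{\sigma}^{p^a} - 1 = (\bar{\sigma} - 1)^{p^a} = 0$.
\end{proof}

\section{Proofs of the main theorems}

The following proposition does not require $X$ to be rationally
connected.

\begin{prop} \label{prop:adj}%
  Let $G$ be a finite group acting on a smooth projective variety $X$
  of dimension $d$ over $k$, let $K = k(X)$, and let $N$ be a normal
  subgroup of $G$. Assume that:
  \begin{enumerate}[\upshape (i)]
  \item $N$ acts non-trivially on $K$, but trivially on every
    $G$-stable intermediate field of $K/k$ of transcendence degree
    less than $d$;
  \item every $G$-invariant character of $N$ with values in $k$ which
    does not contain the trivial character has degree greater than
    $b(d)$.
  \end{enumerate}
  Let $L$ be a $G$-linearised line bundle on $X$. If $N$ acts
  non-trivially on $H^0(X,L)$, then it acts non-trivially on
  $H^0(X,\omega_X \otimes L)$.
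\end{prop}

\begin{proof}
  Note that $d \geq 1$ by (i). We first put (ii) in the form in which
  it will be used.
  \begin{itemize}
  \item[$(*)$] Let $F$ be a $G$-stable intermediate field of $K/k$ on
    which $N$ acts trivially. If $U \neq 0$ is a finite dimensional
    $F$-vector space with a semilinear action of $G$ and $U^N = 0$,
    then $\dim_F U > b(d)$.
  \end{itemize}
  Indeed, $N$ acts $F$-linearly on $U$; let $\theta$ be its
  character. The values of $\theta$ are algebraic numbers lying in
  $K$, so they lie in $k$. Hence
  $\theta(g\rho g^{-1}) = g(\theta(\rho)) = \theta(\rho)$ for
  $g \in G$ and $\rho \in N$, and (ii) applies.

  Let $W \subset H^0(X,L)$ be the kernel of the operator
  $\sum_{\rho \in N}\rho$. It is non-zero and $G$-stable, and
  $W^N = 0$. The rational map defined by $W$ is generically finite. To
  see this, let $F$ be the field generated over $k$ by the ratios of
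  elements of $W$. If its transcendence degree were less than $d$,
  then $N$ would act trivially on $F$. The $F$-span of $W$ in the
  generic stalk of $L$ is a one dimensional quotient of
  $W_F = W \otimes_k F$, so it would have no $N$-invariants,
  contradicting $(*)$.

  Fix an algebraically closed extension $\Omega$ of $K$ of countably
  infinite transcendence degree, and let
  $\xi \in X(K) \subset X(\Omega)$ be the generic point of $X$. We
  will apply \S\ref{sec:systems} and \S\ref{sec:sep} to $X_{\Omega}$,
  on which $\xi$ is a closed point. The group
  $G \times \aut(\Omega/k)$ acts compatibly on $X(\Omega)$ and on
  $W_{\Omega}$, so it acts on weighted systems and on their
  centres. The stabiliser of $\xi$ is
  \[
    \Gamma = \{ (g,\gamma) : \gamma|_K = g|_K \},
  \]
  where $G$ acts on $K$ by $g(f) = f \circ g^{-1}$. The group $\Gamma$
  surjects onto $G$ with kernel $\aut(\Omega/K)$.

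  Call a pair $(F,\cU)$ \emph{admissible} if
  \begin{enumerate}[(a)]
  \item $F$ is a $G$-stable intermediate field of $K/k$ on which $N$
    acts trivially;
  \item $\cU$ is a weighted system on $X_{\Omega}$ whose spaces are
    obtained by extension of scalars from subspaces of $W_F$ which are
    stable under the diagonal action of $G$;
  \item $|\cU| < 1$ and $\cU$ is lc at $\xi$.
  \end{enumerate}
  By $(*)$, the spaces of such a system all have dimension greater
  than $b(d)$. They are preserved by $\Gamma$, and hence so is
  $Z(\cU,\xi)$. Call an admissible pair \emph{fibred} if $Z(\cU,\xi)$
  is defined over $F$ and $\xi$ is a generic point of it over $F$. For
  example, $k$ and the empty system form a fibred pair, with
  $Z(\cU,\xi) = X_{\Omega}$.

  \begin{claim*}
    If $(F,\cU)$ is fibred, then there is an admissible pair
    $(F',\cU')$ with $Z(\cU',\xi) \subsetneq Z(\cU,\xi)$, such that
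    either $Z(\cU',\xi) = \{\xi\}$ or $(F',\cU')$ is fibred.
  \end{claim*}

  \begin{proof}[Proof of claim]
    Put $Z = Z(\cU,\xi)$. As $Z$ is defined over $F$ and preserved by
    $\Gamma$, the elements of $W_{\Omega}$ vanishing on $Z$ form a
    subspace $I \otimes_F \Omega$, where $I \subset W_F$ is
    $G$-stable. We have $I \neq W_F$, since $\xi$ is not a base point
    of $W$. Averaging the $G$-conjugates of an $F$-linear projection
    onto $I$, we get a $G$-stable complement $U$ of $I$, and
    $\dim_F U > b(d)$ by $(*)$. Lemma \ref{lem:cut} now gives a system
    $\cU' = \cU + tU_{\Omega}$ such that $(F,\cU')$ is admissible and
    $Z' = Z(\cU',\xi)$ is strictly contained in $Z$. If $Z' = \{\xi\}$
    we take $F' = F$, so assume that $\dim Z' > 0$.

    Let $F' \subset \Omega$ be the field of definition of $Z'$ over
    $F$, that is, the field generated over $F$ by the coordinates of
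    its Hilbert point. An element of $\aut(\Omega/F)$ preserves $Z'$
    if and only if it fixes $F'$ pointwise. Since $\aut(\Omega/K)$
    preserves $Z'$, we have $F' \subset K$. Since $\Gamma$ preserves
    both $Z'$ and $F$, the field $F'$ is $G$-stable.

    We show that $\xi$ is a generic point of $Z'$ over $F'$. Choose
    any point $\eta \in Z'(\Omega)$ which is generic over $F'$. A
    closed subset of $X_{\Omega}$ which is defined over $F$ and
    contains $\eta$ contains $Z'$, hence $\xi$, hence $Z$. So $\eta$,
    like $\xi$, is a generic point of $Z$ over $F$, and therefore
    $\eta = \gamma(\xi)$ for some $\gamma \in \aut(\Omega/F)$. As
    $\gamma$ preserves $\cU'$, this system is lc at $\eta$ and
    $Z(\cU',\eta) = \gamma(Z')$. But $Z'$ is a centre of $\cU'$
    containing $\eta$, so $\gamma(Z') \subset Z'$, and the two are
    equal because they have the same dimension. Thus $\gamma$ fixes
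    $F'$ pointwise, and $\xi = \gamma^{-1}(\eta)$ is generic in $Z'$
    over $F'$.

    It follows that $K = F'(\xi)$ has transcendence degree
    $\dim Z' > 0$ over $F'$. By (i), $N$ acts trivially on $F'$. So
    $(F',\cU')$ is admissible and fibred.
  \end{proof}

  After at most $d$ applications of the claim we reach an admissible
  pair $(F,\cU)$ with $Z(\cU,\xi) = \{\xi\}$. Let $\rho \in N$ act
  non-trivially on $X$, so that $\rho\xi \neq \xi$. Since $\rho$ acts
  trivially on $F$, condition (b) shows that the element
  $(\rho,\mathrm{id})$ of $G \times \aut(\Omega/k)$ preserves
  $\cU$. Hence $\cU$ is also lc at $\rho\xi$ and has $\{\rho\xi\}$ as
  a centre. Both $\xi$ and $\rho\xi$ are generic points of $X$ over
  $k$, so they are not base points of $W$ and the map defined by $W$
  is quasi-finite at them. By Lemma \ref{lem:nadel}, some element of
  $H^0(X,\omega_X \otimes L) \otimes_k \Omega$ vanishes at $\rho\xi$
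  but not at $\xi$. This element is not fixed by $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
  Keep $k$, $G$ and $N$ fixed. Since $b$ is increasing, we may assume
  that $X$ has least dimension among all varieties satisfying the
  hypotheses. By equivariant resolution of singularities, a $G$-stable
  intermediate field of $k(X)/k$ is the function field of a smooth
  projective $G$-variety, which is rationally connected because $X$
  dominates it. So condition (i) of Proposition \ref{prop:adj}
  holds. Suppose that $N$ has no character of the required kind, which
  is to say that (ii) holds as well.

  Let $L$ be a very ample $G$-linearised line bundle, for example the
  tensor product of the translates of a very ample line bundle. Then
  $N$ acts non-trivially on $H^0(X,L)$, so by the proposition it acts
  non-trivially on $H^0(X,\omega_X^{\otimes j} \otimes L)$ for every
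  $j \geq 0$. However, $X_{\bar{k}}$ has a covering family of free
  rational curves, and $\omega_X$ has negative degree on these
  curves. So $H^0(X,\omega_X^{\otimes j} \otimes L) = 0$ for large
  $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ed}]
  Let $G$ act faithfully on $X$ as in (1), and suppose that
  $b(d) \leq p^{n-1}$. Let $\sigma \in G$ have order $p^n$ and put
  $\tau = \sigma^{p^{n-1}}$.

  Set $H_0 = G$ and let $H_{i+1}$ be the subgroup generated by the
  $H_i$-conjugates of $\tau$. Each $H_{i+1}$ is normal in $H_i$, and
  is normalised by $\sigma$ because $\sigma$ commutes with $\tau$. The
  sequence stabilises at a subgroup $H \ni \tau$ which is generated by
  the $H$-conjugates of $\tau$. We have
  $O_p(H_{i+1}) \subset O_p(H_i)$ and $O_p(G) = \{1\}$, so $H$ is not
  a $p$-group. Hence the subgroup $N$ generated by the elements of $H$
  of order prime to $p$ is non-trivial. It is normal in
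  $G' = H\langle\sigma\rangle$. The quotient $H/N$ is a $p$-group
  generated by the conjugates of $\tau$, so its Frattini quotient, and
  therefore $H/N$ itself, is generated by $\tau$. Thus
  $G' = N\langle\sigma\rangle$.

  By Theorem \ref{thm:char} applied to $G'$ and $N$, and by Lemma
  \ref{lem:linear}(1), there is a representation
  $\pi: G' \to GL_r(\bar{k})$ with $r \leq b(d) \leq p^{n-1}$ and
  $\pi(N) \neq \{1\}$. By Lemma \ref{lem:linear}(2), $\pi(\tau)$ lies
  in $O_p(\pi(G'))$. Then so do all its conjugates, so $\pi(H)$ is a
  $p$-group. This forces $\pi(N) = \{1\}$, and the contradiction
  proves (1).

  By the definition of essential dimension and equivariant resolution,
  $G$ acts faithfully on a smooth projective unirational variety of
  dimension $d = \ed_k(G) \geq 1$. So (1) gives $p^{n-1} < 4^d$, that
  is, $d > (n-1)\log_4 p$. If $p \geq 5$ then $d > n-1$.
\end{proof}

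\begin{rem}
  The restriction to $p \geq 5$ comes from the growth of $b(d)$, and
  counting sections more carefully will not remove it: the line bundle
  $\cO(d)$ on $\bP^d$ has $\binom{2d}{d}$ independent sections while
  its adjoint bundle has none.
\end{rem}

\section{Applications of the main theorems} \label{sec:appl}

As in the last proof, a lower bound for the dimension of a rationally
connected variety with a faithful action of $G$ is also a lower bound
for $\ed_k(G)$. It applies to finite subgroups of Cremona groups too,
since a birational action of a finite group becomes regular on a
suitable smooth projective model.

\subsection{Cyclic and metacyclic groups}

\begin{thm} \label{thm:cyclic}%
  Let $\ell$ be a prime and let $G$ act faithfully on a smooth
  projective rationally connected variety of dimension $d$ over $k$.
  \begin{enumerate}
  \item If $G = \Z/\ell\Z$, then $[k(\zeta_{\ell}):k] \leq b(d)$. In
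    particular, $\ed_{\Q}(\Z/\ell\Z) > \log_4(\ell-1)$, and if the
    Cremona group of rank $d$ over $\Q$ has an element of order $\ell$
    then $\ell \leq b(d) + 1$.
  \item If $G = \Z/\ell\Z \rtimes \Z/m\Z$, with $\Z/m\Z$ acting
    faithfully on $\Z/\ell\Z$, then $m \leq b(d)$. In particular,
    $\ed_k(G) > \log_4 m$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Apply Theorem \ref{thm:char} with $N = \Z/\ell\Z$. The irreducible
  constituents of the resulting character form a non-empty set of at
  most $b(d)$ non-trivial linear characters, stable under both
  $\gal(\bar{k}/k)$ and $G$. The Galois orbit of such a character has
  $[k(\zeta_{\ell}):k]$ elements, and in case (2) its $G$-orbit has
  $m$ elements.
\end{proof}

That only finitely many primes occur as orders in the Cremona group of
rank $d$ over $\Q$ follows from \cite{PS-bir} and \cite{birkar}.
Explicit bounds for its finite subgroups were given by Serre
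\cite{serre} for $d = 2$ and by Zaitsev \cite{zaitsev} for $d = 3$. In
every rank, Haution \cite{haution} has shown that an element of order
$\ell^s$ can only exist if
$s \leq 1 + \lfloor d/(\ell-1) \rfloor + \lfloor \log_{\ell} d
\rfloor$. This places no restriction on $\ell$ itself; together with
Theorem \ref{thm:cyclic}, it bounds the order of every torsion element
explicitly.

\begin{ex}
  We have $3^n > b(n-1)$ for $1 \leq n \leq 8$, the last case being
  $6561 > 6435$. So for the groups $\Z/\ell\Z \rtimes \Z/p^n\Z$ of
  \cite[Corollary 4.4]{BRV}, the inequality $\ed_k(G) \geq n$ also
  holds when $p = 3$ and $n \leq 8$.
\end{ex}

\subsection{Simple groups}

\begin{thm} \label{thm:simple}%
  If a finite simple group $G$ acts faithfully on a smooth projective
  rationally connected variety of dimension $d$ over $\C$, then $G$
  embeds in $GL_{b(d)}(\C)$. In particular,
  $\ed_{\C}(PSL_2(\F_q)) > \log_4((q-1)/2)$ for all prime powers
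  $q \geq 4$.
\end{thm}

\begin{proof}
  Take $N = G$ in Theorem \ref{thm:char}. For the last statement,
  recall that a non-trivial complex representation of $PSL_2(\F_q)$
  has dimension at least $(q-1)/2$.
\end{proof}

\begin{ex}
  Let $G = PSL_2(\F_{65537})$. Since $b(8) = 24310 < 32768$, we get
  $\ed_{\C}(G) \geq 9$. The Sylow subgroups of $G$ give the bound $2$,
  while the conditional bound of \cite[Example 5.5]{BRV}, which uses
  the prime $2$, is $15$.
\end{ex}

The action of $A_5$ on $\bP^1_{\C}$ shows that Theorem \ref{thm:char}
is sharp for $d = 1$. If $\ell = d+1$ is prime, then
$(\Z/\ell\Z)^2 \rtimes SL_2(\F_{\ell})$ acts faithfully on
$\bP^d_{\C}$ and permutes the non-trivial linear characters of
$(\Z/\ell\Z)^2$ transitively, so for these $d$ the bound cannot be
lowered below $d(d+2)$. We have not been able to decide the following:

\begin{ques}
  Does Theorem \ref{thm:char} hold with $b(d)$ replaced by a
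  polynomial in $d$?
\end{ques}

A positive answer would give $\ed_k(G) \geq n$ in Theorem \ref{thm:ed}
for $p = 2, 3$ and all sufficiently large $n$.

\end{document}
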